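\documentclass{amsart}
\usepackage{amsmath, amssymb, mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\vp}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\ta}{\tilde{\alpha}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\wt}{\langle\nu\rangle}

\begin{document}

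\title[Non-algebraic Bernstein-Sato polynomials]{Analytic germs with non-algebraic Bernstein-Sato polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct analytic function germs in three variables whose Bernstein-Sato polynomials are not those of any polynomial or Nash function, in any number of variables. In the opposite direction, we prove that if no two distinct roots of the Bernstein-Sato polynomial of an analytic germ differ by an integer, then the germ can be approximated to any order by Nash germs with the same Bernstein-Sato polynomial and a homeomorphic zero set.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

A basic question of local analytic geometry asks how much of an analytic singularity can be retained by an algebraic one. The analytic type cannot, since the cross-ratios along a singular curve may be transcendentally related (Whitney \cite{Wh}). For discrete invariants, there is a series of positive answers. Algebraic or Nash models exist with the same topological type (Mostowski \cite{Mo} for sets, Bilski, Parusi\'nski and Rond \cite{BPR} for functions), with the same topological type and Hilbert-Samuel function (Adamus and Patel \cite{AP}), and with the same Cohen-Macaulay type (Patel \cite{Pa}). In this paper we study the question for the Bernstein-Sato polynomial. For a non-zero germ $f\in\C\{x\}$ with $f(0)=0$, the \emph{Bernstein-Sato polynomial}, or \emph{$b$-function}, is the monic polynomial $b_f(s)$ of least degree such that
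\[
b_f(s)f^s=P(s)f^{s+1}
\]
for some differential operator $P(s)$ with coefficients in $\C\{x\}[s]$. Its roots are negative rational numbers \cite{Ka1}, so it is a discrete invariant of the germ.

In the first part of the paper, we show that this invariant separates analytic singularities from algebraic ones. There are convergent series $u(t),v(t)$, with rational coefficients, such that the function
\[
f=x^7+y^7+t^3x^2y^5+u(t)x^3y^4+v(t)x^4y^3+t^4x^5y^2
\]
has the $b$-function
\begin{equation}
\label{eq:b7}
(s+1)^2\bigl(s+\tfrac27\bigr)\bigl(s+\tfrac37\bigr)\bigl(s+\tfrac47\bigr)\bigl(s+\tfrac57\bigr)\bigl(s+\tfrac67\bigr)\bigl(s+\tfrac87\bigr)\bigl(s+\tfrac{10}7\bigr),
\end{equation}
and \emph{no polynomial or Nash function, in any number of variables, has this $b$-function} (Theorem~\ref{thm:main} and Example~\ref{ex:seven}). We obtain infinitely many such $b$-functions. Three variables and a one-dimensional critical locus are the least possible, because a germ in two variables, or with an isolated critical point, is a polynomial in suitable coordinates (\cite{Wh}, \cite{Sam}). We know of no earlier example of this kind.

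Exactly two of the roots of \eqref{eq:b7} differ by a non-zero integer. The second part of the paper shows that such a pair is necessary. By Theorem~\ref{thm:approx}, if $b_f$ has none, then $f$ can be approximated to any order by Nash germs with the same $b$-function and a homeomorphic zero set.
\medskip

Let $\K=\R$ or $\C$. We write $\K\{x\}$ for the ring of convergent power series in $x=(x_1,\dots,x_n)$, and $\K\langle x\rangle$ for the subring of \emph{Nash} germs, that is, of series algebraic over $\K[x]$. The $b$-function of a real germ is that of its complexification. A regular function on a smooth complex variety has a local $b$-function at each of its zeros, and a global one, which is their least common multiple. We call any of these an \emph{algebraic $b$-function}. Since a Nash germ is a regular function on an \'etale neighbourhood of the origin, its $b$-function is algebraic.

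Our obstruction is a relation between the roots of an algebraic $b$-function (Theorem~\ref{thm:Galois}). Suppose that the largest root of $b_f(s)/(s+1)$ is non-integral, simple, and alone in its class modulo $\Z$. Then one eigenspace of the nearby cycles is generated, as a $\DD$-module, by a single section spanning the first step of its Hodge filtration. For algebraic $f$, the theorems of Saito and Deligne force this module to be simple. Its Galois conjugates are then simple too, and so each conjugate class contains only one root. This excludes \eqref{eq:b7}, where the class of $-\frac27$ contains one root and the class of $-\frac37$ contains two.

Deligne's theorem fails over a disc. To exploit this we use, like Whitney, a family of lines through the origin of the plane. We show that its $b$-function is determined by the linear relations among certain hypergeometric periods (Proposition~\ref{prop:bfunction}). The implicit function theorem then lets us impose a relation in one eigenspace without creating one in its conjugates.

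The proof of Theorem~\ref{thm:approx} follows the scheme of \cite{Mo}, \cite{BPR} and \cite{AP}, which rests on the theorems of P{\l}oski \cite{Pl} and Varchenko \cite{Va}. The new difficulty is that the functional equation involves derivatives of $f$, and Artin approximation does not apply to differential equations. We bound the roots from above by a weaker equation that is free of derivatives of the unknowns, and from below by a semicontinuity argument.
\medskip

Here is the plan of the paper. Sections~\ref{sec:V} and~\ref{sec:Hodge} collect what we need about the $V$-filtration and about Hodge modules. The obstruction is proved in Section~\ref{sec:Galois}. In Section~\ref{sec:binary} we compute the $b$-functions of families of binary forms, and in Section~\ref{sec:examples} we prove Theorem~\ref{thm:main}. The last two sections contain the proof of Theorem~\ref{thm:approx}.

\section{The $V$-filtration and roots of the $b$-function}
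\label{sec:V}

Let $X$ be a complex manifold, or a smooth complex variety with its Zariski topology, of dimension $n$. Let $f$ be a non-constant holomorphic (resp.\ regular) function vanishing at a point $o$. We shrink $X$ about $o$ whenever convenient.

Let $B_f=\bigoplus_{k\geq0}\OO_X\p_\tau^k\delta$ be the $\DD$-module direct image of $\OO_X$ by the graph of $f$, where $\tau$ is the coordinate on $\C$, and put $s=-\p_\tau\tau$. We regard $B_f$ as a submodule of $\OO_X[s,1/f]f^s$, so that $\delta=f^s$ and $\tau$ acts by $h(s)f^s\mapsto h(s+1)f^{s+1}$. Set $G_f=\DD_X[s]\delta$. The local $b$-function $b_f$ at $o$ is the minimal polynomial of $s$ on $(G_f/\tau G_f)_o$. For regular $f$ it is the same in both topologies, by faithful flatness. The \emph{minimal exponent} $\ta$ of $f$ at $o$ is the negative of the largest root of $b_f(s)/(s+1)$, or $\infty$ if there is no such root.

\begin{theorem}[{\cite{Ka1,Ka2,Ma,Sa1}; for (iv), \cite{Sa5} and \cite{MP}}]
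\label{thm:V}
The module $B_f$ has a decreasing, exhaustive, discrete filtration $(V^\gamma)_{\gamma\in\Q}$ by coherent $\DD_X\langle s,\tau\rangle$-modules with the following properties, where $M^\gamma=M_f^\gamma=V^\gamma/V^{>\gamma}$.
\begin{itemize}
\item[(i)] $\p_\tau V^\gamma\subset V^{\gamma-1}$ and $\tau V^\gamma\subset V^{\gamma+1}$, the latter with equality for $\gamma>0$. The operator $N=s+\gamma$ is nilpotent on $M^\gamma$, and $\delta\in V^{>0}$.
\item[(ii)] The maps $\tau:M^\gamma\to M^{\gamma+1}$ and $\p_\tau:M^{\gamma+1}\to M^\gamma$ commute with $N$ and are bijective for $\gamma\neq0$. For $\gamma=0$, the first is injective and the second is surjective.
\item[(iii)] For $\gamma>0$, the $\DD_X$-module $M^\gamma$ is regular holonomic. Its de Rham complex is the generalized $e^{-2\pi i\gamma}$-eigenspace of the monodromy on the nearby cycles $\psi_f\C[n-1]$, and the monodromy corresponds to $e^{2\pi is}$.
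\item[(iv)] For $0<\alpha\leq1$ and $k\in\N$, one has $\p_\tau^k\delta\in V^\alpha$ near $o$ if and only if $\ta\geq k+\alpha$.
\end{itemize}
\end{theorem}

Decomposition into generalized eigenspaces of $s$ gives, for every $\ell$, a canonical isomorphism of $\DD_X[s]$-modules
\begin{equation}
\label{eq:split}
B_f/V^\ell=\bigoplus_{\gamma<\ell}M^\gamma .
\end{equation}
Let $\delta_\gamma\in M^\gamma$ be the component of $\delta$, and set $G^\gamma=\DD_X[s]\delta_\gamma$. By the \emph{order of $N$} on a module we mean the least $k\geq0$ with $N^k=0$. The next lemma is standard (cf.\ \cite{Ma}, \cite{Sa4}).

\begin{lemma}
\label{lem:roots}
The following hold for the stalks at $o$.
\begin{itemize}
\item[(i)] Given $k\in\N$, we have $V^\ell\subset\tau^kG_f$ for all large $\ell$.
\item[(ii)] We have $\tau G^{\gamma-1}\subset G^\gamma$, with $G^\gamma=0$ for $\gamma\leq0$ and $G^\gamma=M^\gamma$ for large $\gamma$. The multiplicity of $-\gamma$ as a root of $b_f$ is the order of $N$ on $G^\gamma/\tau G^{\gamma-1}$.
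\end{itemize}
\end{lemma}

\begin{proof}
Every element of $B_f$ is mapped into $G_f$ by a power of $\tau$. Since $V^1$ is finitely generated, $V^{1+m}=\tau^mV^1\subset G_f$ for large $m$, and (i) follows. Choose $\ell$ with $V^\ell\subset\tau G_f$. Submodules of \eqref{eq:split} are stable under the projections onto the summands. Hence $G_f/V^\ell=\bigoplus G^\gamma$ and $\tau G_f/V^\ell=\bigoplus\tau G^{\gamma-1}$, which gives (ii).
\end{proof}

\begin{remark}
\label{rem:chain}
Let $\gamma$ run through the positive elements of a class modulo $\Z$, and identify the corresponding stalks $M^\gamma_o$ by means of $\tau$. The $G^\gamma_o$ then form an increasing chain, whose jumps are the roots of $b_f(-s)$ in this class. Consequently:
\begin{itemize}
\item[(1)] The class contains a root of $b_f(-s)$ if and only if $M^\gamma_o\neq0$.
\item[(2)] If it does, the smallest such root is the first $\gamma$ with $\delta_\gamma\neq0$ at $o$, and the largest is the first $\gamma$ with $G^\gamma_o=M^\gamma_o$.
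\item[(3)] If it contains only one, then its multiplicity is the order of $N$ on $M^\gamma_o$.
\end{itemize}
\end{remark}

\section{Hodge modules and Deligne's theorem}
\label{sec:Hodge}

In this section and the next, $X$ is a smooth complex variety, functions are regular, and $\DD$-modules are algebraic. For $0<\alpha\leq1$, we give $M^\alpha$ the filtration $F$ induced by $F_kB_f=\bigoplus_{i\leq k}\OO_X\p_\tau^i\delta$.

\begin{theorem}[{Saito \cite{Sa1,Sa2}}]
\label{thm:Saito}
\begin{itemize}
\item[(i)] The perverse sheaf $\psi_f\Q[n-1]$ and the filtered module $\bigoplus_{0<\alpha\leq1}(M^\alpha,F)$ underlie, up to a shift of $F$, a mixed Hodge module on $X$ with polarizable graded pieces. Its weight filtration is the monodromy filtration of $N$, and the semisimple part $\Theta$ of the monodromy is an automorphism of this Hodge module.
\item[(ii)] A polarizable pure Hodge module on $X$ is, in a unique way, a direct sum of Hodge modules with strict supports in distinct irreducible closed subvarieties $Z$. The summand with support $Z$ is the intermediate extension of a polarizable variation of Hodge structure on a smooth Zariski open subset of $Z$.
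\end{itemize}
\end{theorem}

\begin{theorem}[{Deligne \cite[1.12, 1.13]{De}}]
\label{thm:Deligne}
A polarizable complex variation of Hodge structure on a smooth connected quasi-projective variety is a direct sum of complex subvariations whose underlying local systems are irreducible.
\end{theorem}

\begin{remark}
\label{rem:conj}
Call two rational numbers \emph{conjugate} if they have the same denominator in lowest terms. If $\alpha,\beta>0$ are conjugate, then some automorphism $\sigma$ of the field $\C$ maps $e^{-2\pi i\alpha}$ to $e^{-2\pi i\beta}$. Twisting the coefficients by $\sigma$ is an autoequivalence of the category of perverse sheaves on $X$. Since the nearby cycles and their monodromy are defined over $\Q$, it carries one eigenspace to the other, compatibly with the monodromy. By the Riemann-Hilbert correspondence, $M^\alpha$ and $M^\beta$ therefore have the same support, $N$ vanishes on one if and only if it vanishes on the other, and one is simple if and only if the other is.
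\end{remark}

\section{Conjugate roots of algebraic $b$-functions}
\label{sec:Galois}

\begin{theorem}
\label{thm:Galois}
Let $f$ be a regular function on a smooth complex variety, with local $b$-function $b_f$ and minimal exponent $\ta\in\Q\setminus\Z$ at a point $o$. Suppose that $-\ta$ is a simple root of $b_f$, and that $b_f$ has no other root in $-\ta+\Z$. Then, for every $\beta$ conjugate to $\ta$, the polynomial $b_f$ has exactly one root in $-\beta+\Z$, and this root is simple.
\end{theorem}

\begin{proof}
Write $\ta=k+\alpha$, with $k\in\N$ and $0<\alpha<1$. By Remark~\ref{rem:chain}, after shrinking $X$, we have $N=0$ on $M^{\ta}$ and $M^{\ta}=\DD_X\delta_{\ta}$. By Theorem~\ref{thm:V}(iv), we may also assume that $F_kB_f\subset V^\alpha$ and $F_{k-1}B_f\subset V^1$. Let $m\in M^\alpha$ be the class of $\p_\tau^k\delta$. It is the image of $\delta_{\ta}$ under the isomorphism $\p_\tau^k:M^{\ta}\to M^\alpha$. Hence
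\begin{equation}
\label{eq:cyclic}
M^\alpha=\DD_Xm\qquad\text{and}\qquad F_kM^\alpha=\OO_Xm .
\end{equation}
A cyclic module over a local ring is indecomposable. So, in any decomposition of $(M^\alpha,F)$ into a direct sum of filtered $\DD$-modules near a point, the germ of $m$ lies in a single summand. By \eqref{eq:cyclic}, all other summands vanish near that point. We will use this observation twice.

By Remark~\ref{rem:conj}, $N$ vanishes on $M^\beta$ for all $\beta\in(0,1)$ conjugate to $\alpha$. The sum of these modules is the kernel of a cyclotomic polynomial evaluated at $\Theta$, so it underlies a direct summand of the mixed Hodge module of Theorem~\ref{thm:Saito}(i). This summand is pure and polarizable, because $N=0$ on it. Its decomposition by strict supports is preserved by $\Theta$, and thus induces a filtered decomposition of $M^\alpha$. By the observation, after shrinking $X$ about $o$, only one support $Z$ occurs in $M^\alpha$. Therefore $M^\alpha$ is the intermediate extension of a polarizable complex variation of Hodge structure $\mathcal V$ on a smooth affine open set $Z^\circ\subset Z$, namely of an eigenspace of $\Theta$ on a rational variation.

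Decompose $\mathcal V$ as in Theorem~\ref{thm:Deligne}. This gives a filtered decomposition of $M^\alpha$ near any point of $Z^\circ$, in which no summand vanishes. By the observation again, there is only one summand. Thus the local system of $\mathcal V$ is irreducible, and $M^\alpha$ is a simple $\DD_X$-module.

Let now $\gamma>0$ be conjugate to $\alpha$. By Remark~\ref{rem:conj}, the module $M^\gamma$ is simple, it is non-zero at $o$, and $N=0$ on it. Its submodule $G^\gamma$ is therefore $0$ or $M^\gamma$. Hence the chain of Remark~\ref{rem:chain} has exactly one jump, and the corresponding root is simple.
\end{proof}

The following consequence covers global $b$-functions as well.

\begin{corollary}
\label{cor:obstruction}
Let $d\geq5$ be prime to $6$, and let $b(s)$ be a polynomial with roots in $\frac1d\Z$. Suppose that the largest root of $b$ is $-\frac2d$, that this root is simple, that $b$ has no other root in $-\frac2d+\Z$, and that $b(-1-\frac3d)=0$. Then $b$ is not an algebraic $b$-function.
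\end{corollary}

\begin{proof}
Suppose it is. Then there are a regular function $g$ on a smooth variety $X$ and a point $o$ at which the local $b$-function $b_g$ divides $b$ and vanishes at $-1-\frac3d$. Since $\frac2d$ and $\frac3d$ are conjugate, Remarks~\ref{rem:chain} and~\ref{rem:conj} show that $b_g$ has a root in $-\frac2d+\Z$. So $g$ satisfies the hypotheses of Theorem~\ref{thm:Galois}, with $\ta=\frac2d$. To reach a contradiction, it suffices to show that $b_g(-\frac3d)=0$.

Shrink $X$ so that $b_g$ is the global $b$-function of $g$. The log canonical threshold of $g$ on $X$ is then $\frac2d$ \cite[Thm.\,10.6]{Ko}. Recall that the multiplier ideal $\JJ(g^c)$ is defined by the conditions $v(h)+a(v)>c\,v(g)$, where $v$ runs through the divisorial valuations and $a(v)$ is the log discrepancy. Thus $\JJ(g^{2/d})$ is the radical ideal of the union of the centres of those $v$ for which $a(v)=\frac2dv(g)$. Let $Z$ be an irreducible component of this union, and let $v$ be such a valuation with centre $Z$.

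If $Z$ were a divisor, we would have $a(v)=1$ and $d=2v(g)$, which is impossible. So at a general point of $Z$ there are two local coordinates $z_1,z_2$ belonging to $\JJ(g^{2/d})$. The divisor $z_1z_2=0$ is log canonical, hence $v(z_1)+v(z_2)\leq a(v)$, and we may assume that $v(z_1)\leq\frac12a(v)$. Then $v(z_1)+a(v)\leq\frac3dv(g)$, so that $z_1\notin\JJ(g^{3/d})$. Thus $g$ has a jumping coefficient in $(\frac2d,\frac3d]$. The jumping coefficients in $(0,1]$ are roots of $b_g(-s)$ \cite[Thm.\,B]{ELSV}, and these lie in $\frac1d\Z$. Hence $b_g(-\frac3d)=0$.
\end{proof}

\section{Families of binary forms and their periods}
\label{sec:binary}

In this section and the next, $x$, $y$ and $t$ are single variables. Fix $d\geq4$, and let
\begin{equation}
\label{eq:f}
f=x^d+y^d+\sum_{k=2}^{d-2}a_k(t)x^ky^{d-k},\qquad a_k\in R\coloneqq\C\{t\},\quad a_k(0)=0 .
\end{equation}
We grade $A=R[x,y]$ by the degree in $x,y$, and put $D=A\langle\p_x,\p_y,\p_t\rangle$. The operator in the functional equation for $f$ may be replaced by its homogeneous component of degree $-d$, so it may be taken in $D[s]$. Let $J=(\p_xf,\p_yf)\subset A$. By Nakayama's lemma, $A_k/J_k$ is generated over $R$ by the monomials $x^my^{m'}$ of degree $k$ with $m,m'\leq d-2$. In particular, $A_k\subset J$ for $k\geq2d-3$.

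\begin{lemma}
\label{lem:bound}
\begin{itemize}
\item[(i)] $b_f$ divides $(s+1)\prod_{k=2}^{2d-2}(s+\frac kd)$, and is divisible by $(s+1)^2$.
\item[(ii)] If $f^{-\beta}\notin Df^{1-\beta}$, then $b_f(-\beta)=0$. The converse holds for $\beta\geq1$.
\end{itemize}
\end{lemma}

\begin{proof}
For $h\in A_k$ we have $(ds+k+2)hf^s=\p_x(xhf^s)+\p_y(yhf^s)$. By iteration, $\prod_{k=2}^{2d-2}(ds+k)f^s\in DA_{2d-3}f^s\subset DJf^s$. Since $(s+1)Jf^s\subset Df^{s+1}$, the first claim of (i) follows.

Write $b_f=(s+1)c(s)$ and $b_f(s)f^s=(P_0+(s+1)P_1(s))f^{s+1}$. Then $P_0\cdot1=0$. Dividing by $s+1$ and setting $s=-1$, we see that $c(-1)f^{-1}$ lies in the $D$-module generated by $1$ and the logarithmic derivatives of $f$. Factor $f=\ell_1\cdots\ell_d$, with $\ell_i=x-\xi_i(t)y$. If $c(-1)\neq0$, it follows that $f^{-1}$, and hence $(\ell_1\ell_2)^{-1}$, belongs to $\sum_iA[1/\ell_i]$. Take components of degree $-2$, and set $y=1$, $t=0$. Then $dx/((x-\xi_1(0))(x-\xi_2(0)))$ becomes a sum of rational forms on $\PP^1$, each with at most one pole. Such forms have no residues, a contradiction. This proves (i).

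The first claim of (ii) follows by setting $s=-\beta$ in the functional equation. The converse is a case of \cite[\S6]{Ka1}, and can be seen as follows. If $f^{-\beta}=Pf^{1-\beta}$, then $f^s-Pf^{s+1}\in(s+\beta)A[s]f^{s-l}$ for some $l\geq1$. The polynomial $b_f(s-1)\cdots b_f(s-l)$ maps $f^{s-l}$ into $D[s]f^s$. By (i), it does not vanish at $-\beta$ when $\beta\geq1$. Hence $s+\beta$ is surjective on $G_f/\tau G_f$, and cannot divide the minimal polynomial of $s$.
\end{proof}

We test the condition in (ii) by means of hypergeometric integrals (cf.\ \cite{DM}). Fix $j\in\{1,\dots,d-1\}$, and grade the $D$-module $L=A[1/f]f^{-j/d}$ so that $f^{-j/d}$ has degree $-j$. Let $\zeta=e^{2\pi i/d}$. When $\sum|a_k|<1$, the number $f(\zeta^l\rho,1)$ has positive real part for all $l\in\Z$ and $\rho\geq0$, and we use the principal branch of its powers. For $r\in\{1,\dots,d-1\}\setminus\{j\}$ and $g\in L$ of degree $-2$, set
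\[
\lambda_r(g)=\sum_{l=0}^{d-1}\zeta^{-lr}\int_0^\infty g(\zeta^l\rho,1)\,\zeta^l\,d\rho\ \in R .
\]
We let $\lambda_r$ vanish in all other degrees. The map $\lambda=(\lambda_r)_r:L\to R^{d-2}$ is $R$-linear and commutes with $\p_t$.

For $\nu=(\nu_2,\dots,\nu_{d-2})\in\N^{d-3}$, put $|\nu|=\sum\nu_k$ and $\wt=\sum k\nu_k$. Let $m+m'+2=k\equiv j\pmod d$. The binomial expansion of $f^{-k/d}$ about $x^d+y^d$ and Euler's beta integral give
\begin{equation}
\label{eq:series}
\Gamma\bigl(\tfrac kd\bigr)\lambda_r(x^my^{m'}f^{-k/d})
=\sum_{\nu}\frac{(-a)^\nu}{\nu!}\,\Gamma\Bigl(\frac{m+1+\wt}{d}\Bigr)\,\Gamma\Bigl(|\nu|+\frac{m'+1-\wt}{d}\Bigr),
\end{equation}
where the sum is over those $\nu$ for which $m+1+\wt\equiv r\pmod d$. The series converges for $\sum|a_k|<1$.

\begin{lemma}
\label{lem:periods}
The map $\lambda$ induces an isomorphism $L/(\p_xL+\p_yL)\to R^{d-2}$.
\end{lemma}

\begin{proof}
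Let $g=hf^{-k/d}$, with $h\in A_{k-1}$ and $k\equiv j\pmod d$, be an element of degree $-1$. The $l$-th integral in $\lambda_r(\p_xg)$ equals $-h(0,1)$. By Euler's relation, $(\p_yg)(x,1)=-\p_x(xg(x,1))$, so the $l$-th integral in $\lambda_r(\p_yg)$ equals $-\zeta^{lj}h(1,0)$. Both sums over $l$ vanish, because $r\not\equiv0,j$. Thus $\lambda$ is defined on the quotient.

The quotient is concentrated in degree $-2$, since $\p_x(xg)+\p_y(yg)=(\deg g+2)g$ for homogeneous $g$. In it, we have the usual reduction of the pole order,
\[
(h_1\p_xf+h_2\p_yf)f^{-k/d}=\tfrac{d}{k-d}(\p_xh_1+\p_yh_2)f^{1-k/d}.
\]
The quotient is therefore generated over $R$ by the elements $x^my^{m'}f^{-k/d}$ with $m,m'\leq d-2$ and $m+m'+2=k\in\{j,j+d\}$. There is exactly one of them for each value of $m+1$ in $\{1,\dots,d-1\}\setminus\{j\}$. By \eqref{eq:series}, the matrix of $\lambda$ on these $d-2$ generators is diagonal and invertible at $t=0$. The lemma follows.
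\end{proof}

For $T\subset\{2,\dots,d-2\}$, define
\[
b_{d,T}(s)=(s+1)\prod_{k=2}^{d+1}\Bigl(s+\frac kd\Bigr)\prod_{j\in T}\Bigl(s+1+\frac jd\Bigr).
\]

\begin{proposition}
\label{prop:bfunction}
We have $b_f=b_{d,T}$, where $T$ is the set of those $j\in\{2,\dots,d-2\}$ for which a non-trivial linear combination of the $\lambda_r$, with constant coefficients, vanishes on $A_{j-2}f^{-j/d}$.
\end{proposition}

\begin{proof}
Fix $j\in\{1,\dots,d-1\}$. For $k\equiv j\pmod d$, let $E_k=\lambda(Df^{-k/d})$. Since $\lambda$ vanishes on $\p_xL+\p_yL$, this is the $R\langle\p_t\rangle$-submodule of $R^{d-2}$ generated by $\lambda(A_{k-2}f^{-k/d})$. Thus $E_k=0$ for $k\leq1$. By the proof of Lemma~\ref{lem:periods}, $E_j\neq0$ if $j\geq2$, and $E_{j+d}=R^{d-2}$. By Lemma~\ref{lem:bound}(ii), $-\frac kd$ is a root of $b_f$ whenever $E_k\neq E_{k-d}$. This gives the roots with $2\leq k\leq d-1$ and with $k=d+1$, as well as the root $-1-\frac jd$ in case $E_j\neq R^{d-2}$.

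Suppose that $E_j=R^{d-2}$, and let $Q=L/Df^{-j/d}$. By Lemma~\ref{lem:periods}, $Q=\p_xQ+\p_yQ$. Since $Jf^{-k/d}\subset Df^{1-k/d}$ for all $k\equiv j\pmod d$, the variables $x,y$ act locally nilpotently on $Q$. By Kashiwara's lemma \cite[\S1.6]{HTT}, $Q$ is then free over $\C[\p_x,\p_y]$. Hence $Q=0$, and $-1-\frac jd$ is not a root, by Lemma~\ref{lem:bound}(ii).

Finally, $R$ is a simple $R\langle\p_t\rangle$-module with endomorphism ring $\C$. So every submodule of $R^{d-2}$ is spanned by constant vectors, and $E_j\neq R^{d-2}$ if and only if a non-zero constant linear form vanishes on $E_j$. The multiplicities, and the absence of other roots, follow from Lemma~\ref{lem:bound}(i).
\end{proof}

For an interval of integers $I=[p,q]\subset[2,d-2]$ and for $k\in I$, define
\begin{equation}
\label{eq:Phi}
\Phi_{I,k}(a)=\sum_{e\geq0}\ \sum_{\wt=k+de}(-1)^{|\nu|-1}\Bigl(\frac{q+1}{d}\Bigr)_{e}\Bigl(\frac{d+1-p}{d}\Bigr)_{|\nu|-1-e}\,\frac{a^\nu}{\nu!}\,,
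\end{equation}
where $(c)_e=c(c+1)\cdots(c+e-1)$; note that $e\leq|\nu|-1$ in every term. By \eqref{eq:series}, this is a non-zero constant multiple of $\lambda_r(x^{q-k}y^{k-p}f^{-j/d})$, for $j=q-p+2$ and $r=q+1$. It is a convergent series in $a=(a_2,\dots,a_{d-2})$ with rational coefficients, and
\begin{equation}
\label{eq:quadratic}
\Phi_{I,k}=a_k-\frac{d+1-p}{2d}\sum_{l+l'=k}a_la_{l'}-\frac{q+1}{2d}\sum_{l+l'=k+d}a_la_{l'}+O(|a|^3).
\end{equation}

\begin{corollary}
\label{cor:intervals}
Suppose there is a root of unity $\omega$ such that $a_k(\omega t)=\zeta^ka_k(t)$ for all $k$. Then $b_f=b_{d,T}$, where $j\in T$ if and only if there is an interval $I\subset[2,d-2]$, consisting of $j-1$ integers, such that $\Phi_{I,k}(a(t))\equiv0$ for all $k\in I$.
\end{corollary}

\begin{proof}
By \eqref{eq:series}, the substitution $t\mapsto\omega t$ multiplies $\lambda_r(x^my^{m'}f^{-j/d})$ by $\zeta^{r-m-1}$. For fixed $m$, these factors are distinct. Hence, if $\sum c_r\lambda_r$ vanishes on $A_{j-2}f^{-j/d}$, so does each $\lambda_r$ with $c_r\neq0$. This cannot happen for $r<j$, since $\lambda_r(x^{r-1}y^{j-1-r}f^{-j/d})$ is a unit. For $r>j$, it is the stated condition for $I=[r-j+1,r-1]$.
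\end{proof}

\section{Non-algebraic $b$-functions}
\label{sec:examples}

We first show that, for analytic germs, the set $T$ can be prescribed at will once $d$ is large enough.

\begin{proposition}
\label{prop:realize}
Let $d\geq7$, and let $T$ be a set of integers $j\geq2$ whose sum is at most $(d+2)/3$. Then there is a germ $f$ of the form \eqref{eq:f}, with rational Taylor coefficients, such that $b_f=b_{d,T}$.
\end{proposition}

\begin{proof}
Let $m=\lfloor(d-1)/3\rfloor$. Then $m\geq2$, $d\geq3m+1\geq2m+3$, and $\sum_{j\in T}j\leq m+1$. We can thus choose, for $j\in T$, intervals $I_j\subset[m+1,2m]$ of $j-1$ integers which are pairwise disjoint and non-adjacent. Call an index $k\in[2,d-2]$ \emph{free} if it lies in no $I_j$. Let $\Sigma$ be the germ in the space of the variables $a$ defined by
\[
\Phi_{I_j,k}(a)=0,\qquad j\in T,\ k\in I_j .
\]
By \eqref{eq:quadratic} and the implicit function theorem, $\Sigma$ is a graph: each non-free $a_k$ is a convergent series in the free ones, of order at least two and with rational coefficients. Moreover, $\Sigma$ is invariant under $(a_k)\mapsto(\zeta^ka_k)$.

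Let $I=[p,q]\subset[2,d-2]$ be an interval of $j-1$ integers, with $j\notin T$. We claim that some $\Phi_{I,k}$ does not vanish identically on $\Sigma$. If $I$ contains a free index $k$, this is clear from the linear term. Otherwise, $I$ is a proper subinterval of one of the chosen intervals, say $I'=[p',q']$. On $\Sigma$ we then have
\begin{equation}
\label{eq:difference}
\Phi_{I,p}=\Phi_{I,p}-\Phi_{I',p}=\frac{p-p'}{2d}\sum_{l+l'=p}a_la_{l'}+\frac{q'-q}{2d}\sum_{l+l'=p+d}a_la_{l'}+O(|a|^3),
\end{equation}
where the sums may be restricted to free indices. The two sums have no monomial in common. If $p>p'$, then $m+2\leq p\leq2m$, so $p$ is a sum of two integers from $[2,m]$, and these are free. If $p=p'$, then $q<q'$ and $m+1\leq p\leq2m-1$. In this case $4m+2\leq p+d\leq2d-4$, so $p+d$ is a sum of two integers from $[2m+1,d-2]$, which are free as well. In both cases the quadratic part of \eqref{eq:difference} is non-zero, and the claim follows.

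Now set $a_k=c_kt^k$ for the free $k$, and determine the other $a_k(t)$ by the condition $a(t)\in\Sigma$. For general rational $c_k$, the finitely many non-zero series furnished by the claim remain non-zero. We have $a_k(\zeta t)=\zeta^ka_k(t)$ for all $k$, and so $b_f=b_{d,T}$, by Corollary~\ref{cor:intervals}.
\end{proof}

\begin{theorem}
\label{thm:main}
There are infinitely many polynomials which are $b$-functions of analytic germs in three variables, but are not the local or global $b$-function of any regular function on a smooth complex variety of any dimension.

More precisely, let $d\geq7$ be prime to $6$, and let $T$ be a set of integers with smallest element $3$ and with sum at most $(d+2)/3$. Then $b_{d,T}$ is the $b$-function of a germ in $\R\{t\}[x,y]$ with rational Taylor coefficients, and it is not an algebraic $b$-function.
\end{theorem}

\begin{proof}
The germ is given by Proposition~\ref{prop:realize}. Since $2\notin T$ and $3\in T$, the polynomial $b_{d,T}$ satisfies the hypotheses of Corollary~\ref{cor:obstruction}.
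\end{proof}

\begin{example}
\label{ex:seven}
Let $d=7$ and $T=\{3\}$, so that $b_{d,T}$ is the polynomial \eqref{eq:b7}. Set $a_2=t^3$ and $a_5=t^4$, and let $a_3=u(t)$, $a_4=v(t)$ be the solution of $\Phi_{[3,4],3}=\Phi_{[3,4],4}=0$ that vanishes at $t=0$. By \eqref{eq:quadratic},
\[
u=\tfrac5{14}t^8+\cdots,\qquad v=\tfrac5{14}t^6+\cdots .
\]
Corollary~\ref{cor:intervals} applies, with $\omega=\zeta^3$. The intervals containing $2$ or $5$ do not contribute, because $\Phi_{I,2}=t^3+\cdots$ and $\Phi_{I,5}=t^4+\cdots$. Neither do $\{3\}$ and $\{4\}$, because \eqref{eq:difference} gives
\[
\Phi_{\{3\},3}=\tfrac1{14}t^8+\cdots,\qquad\Phi_{\{4\},4}=\tfrac1{14}t^6+\cdots .
\]
Hence the $b$-function of this germ is \eqref{eq:b7}. Its zero set consists of seven smooth surfaces through the $t$-axis. It has the same topological type and the same Hilbert-Samuel function as the algebraic surface $x^7+y^7=0$ in $\C^3$.
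\end{example}

\begin{remark}
\label{rem:more}
\begin{itemize}
\item[(1)] The polynomials of Theorem~\ref{thm:main} are not Bernstein-Sato polynomials $b_{\mathfrak a}$ of ideals on smooth affine varieties either. Indeed, if $\mathfrak a=(g_1,\dots,g_r)$, then $(s+1)b_{\mathfrak a}(s)$ is the $b$-function of $\sum z_ig_i$, where the $z_i$ are new variables \cite{Mu}. The hypotheses of Corollary~\ref{cor:obstruction} are not affected by the factor $s+1$.
\item[(2)] There are examples with arbitrarily large minimal exponent. Let $f$ be as in Example~\ref{ex:seven}, and write $b_f=(s+1)c(s)$. By Saito's Thom-Sebastiani theorem \cite{Sa3}, the $b$-function of $f+z_1^2+\dots+z_{2k}^2$ is $(s+1)c(s+k)$. By Theorem~\ref{thm:Galois}, no Nash germ has this $b$-function.
\end{itemize}
\end{remark}

\section{Deformations with a simultaneous resolution}
\label{sec:deform}

From now on, $x=(x_1,\dots,x_n)$ again. Let $w=(w_1,\dots,w_l)$, and let $X\subset\C^n$ and $W\subset\C^l$ be small neighbourhoods of the origins. For $F\in\C\{x,w\}$ and $c\in W$, write $F_c=F(\cdot,c)$. We always assume that $F_0\neq0$ and $F_0(0)=0$.

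\begin{definition}
We say that $F$ \emph{has a simultaneous resolution} if there are a manifold $Y$ and a proper holomorphic map $\pi:Y\to X\times W$ such that $\pi$ is an isomorphism over $\{F\neq0\}$, and near each point of $Y$ there are coordinates $(y,w\circ\pi)$ in which $F\circ\pi$ is a monomial in $y$ times a unit.
\end{definition}

A holonomic module $M$ on $X\times W$ will be called \emph{non-characteristic} if its characteristic variety contains no non-zero covector of the form $\sum c_idw_i$. We write $M|_c=M/(w-c)M$.

\begin{theorem}[{Kashiwara; see \cite[Ch.\,4]{Ka3}, \cite[\S4.3]{HTT}}]
\label{thm:nonchar}
The functor $M\mapsto M|_c$ is exact on non-characteristic modules. The module $M|_c$ is holonomic, and its characteristic variety is the image in $T^*X$ of the part of that of $M$ lying over $w=c$. Its de Rham complex is, up to a shift, the restriction of that of $M$. In particular, $M|_c$ vanishes at $x$ if and only if $M$ vanishes at $(x,c)$.
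\end{theorem}

The next lemma is a variant of a theorem of Dimca, Maisonobe, Saito and Torrelli \cite{DMST}, who assume instead transversality to a Whitney stratification.

\begin{lemma}
\label{lem:restrict}
Suppose that $F$ has a simultaneous resolution. Then the modules $M_F^\gamma$ are non-characteristic. For $c\in W$, the restriction $B_F\to B_{F_c}$ maps $V^\gamma B_F$ onto $V^\gamma B_{F_c}$, and induces isomorphisms $M_F^\gamma|_c\cong M^\gamma_{F_c}$ which preserve $N$ and $\delta_\gamma$.
\end{lemma}

\begin{proof}
We have $\psi_F\C=R\pi_*\psi_{F\circ\pi}\C$. Near a zero of $F\circ\pi$, the unit can be absorbed in one of the coordinates $y$, so $\psi_{F\circ\pi}\C$ is locally a pull-back from the space of the $y$. By the estimate for the micro-support of a proper direct image \cite[Prop.\,5.4.4]{KS} and by Theorem~\ref{thm:V}(iii), $M_F^\gamma$ is non-characteristic for $\gamma>0$. By Theorem~\ref{thm:V}(ii), it is so for all $\gamma$. Moreover, proper base change shows that $\psi_F\C$ restricts to $\psi_{F_c}\C$, compatibly with the monodromy. Hence, for $\gamma>0$, the modules $M_F^\gamma|_c$ and $M_{F_c}^\gamma$ have isomorphic de Rham complexes, and thus equal characteristic cycles.

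Let $U^\gamma$ be the image of $V^\gamma B_F$ in $B_{F_c}=B_F/(w-c)B_F$. By \eqref{eq:split}, we have $B_{F_c}/U^\gamma=\bigoplus_{\beta<\gamma}M_F^\beta|_c$. For large $k$, the module $U^\gamma$ contains $\tau^kG_{F_c}$. So locally it contains $V^\ell B_{F_c}$ for some $\ell>\gamma$, by Lemma~\ref{lem:roots}(i). We obtain an $s$-linear surjection
\[
\bigoplus_{\beta<\ell}M_{F_c}^\beta\longrightarrow\bigoplus_{\beta<\gamma}M_F^\beta|_c .
\]
It kills the summands with $\beta\geq\gamma$, so that $V^\gamma B_{F_c}\subset U^\gamma$. It also induces surjections $M_{F_c}^\beta\to M_F^\beta|_c$, which are independent of $\gamma$ and commute with $\tau$. For $\beta>0$, they are injective by the equality of characteristic cycles. For $\beta\leq0$, they are then injective because the maps $\tau^k:M_{F_c}^\beta\to M_{F_c}^{\beta+k}$ are. Hence $U^\gamma=V^\gamma B_{F_c}$, and the lemma follows.
\end{proof}

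We will need a form of Nakayama's lemma. Arguments of this type are familiar from the theory of relative holonomic modules (cf.\ \cite[\S3]{BVWZ}).

\begin{lemma}
\label{lem:Nakayama}
Let $\dim W=1$, let $M$ be non-characteristic, and let $m_1,\dots,m_k$ be sections of $M$. If they generate the $\DD_X$-module $M|_0$ at $x=0$, then they generate $M|_c$ at $x=0$ for all sufficiently small $c$.
\end{lemma}

\begin{proof}
Let $\RR=\OO_{X\times W}\langle\p_{x_1},\dots,\p_{x_n}\rangle$. Choose a good filtration of $M$. Then $\gr M$ is annihilated by a homogeneous symbol which is monic in the symbol of $\p_w$, so the filtration is also good over $\RR$. Give $Q=M/\sum\RR m_i$ the quotient filtration $(Q_i)$, and let $\Lambda\subset T^*X\times W$ be the support of $\gr Q$. By Theorem~\ref{thm:nonchar}, $\dim(\Lambda\cap\{w=0\})\leq n$. It suffices to prove that $\dim\Lambda\leq n$ near the origin. Indeed, then $\dim(\Lambda\cap\{w=c\})<n$ for small $c\neq0$, and $Q/(w-c)Q=0$ by Bernstein's inequality.

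Pass to the stalks at the origin, so that $\gr Q$ is a finite graded module over $\C\{x,w\}[\xi_1,\dots,\xi_n]$. Suppose that it has a minimal prime $\mathfrak q$ of dimension greater than $n$. This dimension is then $n+1$, and $w\notin\mathfrak q$. Let $\mathfrak p$ be a prime minimal over $\mathfrak q+(w)$. It has dimension $n$, so $(\gr Q)_{\mathfrak p}$ is one-dimensional and $w$ is a parameter for it. Denote by $E_1^0$ and $E_1^1$ the kernel and the cokernel of $w$ on $\gr Q$. Then
\begin{equation}
\label{eq:length}
\operatorname{length}(E_1^1)_{\mathfrak p}-\operatorname{length}(E_1^0)_{\mathfrak p}>0,
\end{equation}
since this difference is the multiplicity of the parameter $w$.

The modules $E_1^0,E_1^1$ form the first page of the spectral sequence of the filtered complex $w:Q\to Q$, and the difference \eqref{eq:length} is the same on every later page. By hypothesis, $w$ is a surjective endomorphism of the Noetherian $\RR$-module $Q$, hence an automorphism. As the filtration is good, there is $r$ with $w^{-1}Q_i\subset Q_{i+r}$ for all $i$. Thus all sufficiently late pages vanish, contradicting \eqref{eq:length}.
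\end{proof}

Finally, the existence of a simultaneous resolution is guaranteed by finitely many polynomial equations. The same device is used in rigid geometry by Yang \cite[\S2]{Ya}.

\begin{lemma}
\label{lem:descent}
Let $f\in\K\{x\}$ be a non-zero germ with $f(0)=0$. There is a finitely generated $\K[x]$-subalgebra $C\subset\K\{x\}$, containing $f$, with the following property. If $\vp:C\to\C\{x,w\}$ is a homomorphism of $\K[x]$-algebras such that $\vp(h)-h\in(x)^2+(w)$ for all $h\in C$, then $\vp(f)$ has a simultaneous resolution.
\end{lemma}

\begin{proof}
By Hironaka's theorem \cite{Hi}, there is a regular closed subscheme $Y\subset\PP^r_{\K\{x\}}$, birational over $\operatorname{Spec}\K\{x\}$ and isomorphic to it where $f\neq0$, on which $f$ has simple normal crossings. At each closed point of $Y$, choose a regular system of parameters $e_1,\dots,e_r,y_1,\dots,y_n$ of $\PP^r_{\K\{x\}}$ such that $Y$ is defined by $e=0$ and $f|_Y$ is a monomial in $y$ times a unit. These properties hold on a principal open subset of a standard affine chart. We may assume that the Jacobian determinant of $(e,y)$, with respect to $x$ and the affine coordinates, is invertible there. Finitely many such sets cover $Y$.

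By \cite[\S8]{EGA}, there is a finitely generated $C$ over which the scheme $Y$, the covering, the functions $e$ and $y$, the units, the monomial expressions for $f$, and the isomorphism over $f\neq0$ are all defined. Changing the base by $\vp$, we obtain a closed analytic subspace $Y'\subset\PP^r\times X\times W$, isomorphic to $X\times W$ where $\vp(f)\neq0$. By the congruence, its fibre over the origin is the complex closed fibre of $Y$, and the values of the Jacobian determinants along this fibre are unchanged. Hence $Y'$ is smooth along the fibre, with local coordinates $(y,w)$ in which $\vp(f)$ is a monomial in $y$ times a unit. By properness, this holds on all of $Y'$ after shrinking $X\times W$.
\end{proof}

\section{Mostowski theorem with Bernstein-Sato equisingularity}
\label{sec:approx}

\begin{theorem}
\label{thm:approx}
Let $f\in\K\{x\}$ be a non-zero germ with $f(0)=0$. For every $\mu\in\N$, there exist $\hat f\in\K\langle x\rangle$ and a homeomorphism germ $h:(\K^n,0)\to(\K^n,0)$ such that:
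\begin{itemize}
\item[(i)] $\hat f-f\in(x)^{\mu+1}$.
\item[(ii)] $h(f^{-1}(0))=\hat f^{-1}(0)$.
\item[(iii)] The roots of $b_{\hat f}$ and of $b_f$ meet the same classes modulo $\Z$. In each class, the roots of $b_{\hat f}$ lie between the smallest and the largest root of $b_f$.
\item[(iv)] A root of $b_f$ which is alone in its class is a root of $b_{\hat f}$ of the same multiplicity.
\end{itemize}
In particular, if no two distinct roots of $b_f$ differ by an integer, then $b_{\hat f}=b_f$.
\end{theorem}

By Example~\ref{ex:seven}, the last conclusion can fail as soon as there is one pair of such roots. In the proof, we may assume that $\mu$ is at least the order of $f$. The two hypersurfaces then also have the same Hilbert-Samuel function.

\subsection{Nested approximation and normal systems}
\label{subsec:normal}

We use the following form of P{\l}oski's theorem.

\begin{theorem}[{\cite[Thm.\,2.1]{BPR}}]
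\label{thm:BPR}
Let $\bar y\in\K\{x\}^m$ solve a system of polynomial equations over $\K[x]$, and let $\bar y_i$ depend only on $x_1,\dots,x_{\sigma(i)}$, with $\sigma$ non-decreasing. Then there are variables $z=(z_1,\dots,z_l)$, a non-decreasing function $\kappa$, a solution $\hat y(x,z)$ of the system with $\hat y_i\in\K\langle x_1,\dots,x_{\sigma(i)},z_1,\dots,z_{\kappa(i)}\rangle$, and $\bar z\in\K\{x\}^l$ with $\bar z(0)=0$, such that $\bar y(x)=\hat y(x,\bar z(x))$ and $\bar z_1,\dots,\bar z_{\kappa(i)}$ depend only on $x_1,\dots,x_{\sigma(i)}$.
\end{theorem}

After a linear change of coordinates, which we fix from now on, $f$ has a \emph{normal system} (see \cite{BPR} or \cite[\S10.2]{AP}). It consists of units $u_i\in\K\{x_1,\dots,x_i\}$ and distinguished polynomials $f_i\in\K\{x_1,\dots,x_{i-1}\}[x_i]$, for $0\leq i\leq n$, such that $f=u_nf_n$, $f_0=1$, and $u_{i-1}f_{i-1}$ is the first non-zero generalized discriminant of $f_i$. (If some $f_i$ equals $1$, so do all those of lower index.) These conditions, including the vanishing of the earlier discriminants, are polynomial relations among $f$, the $u_i$, and the coefficients of the $f_i$.

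Suppose that such a system depends analytically on a parameter $w$, and that the non-leading coefficients of the $f_i$ vanish at $x=0$ for all $w$. Varchenko's theorem \cite{Va} (cf.\ \cite[\S9]{AP}) asserts that the zero sets of the $f_n(\cdot,w)$, for small $w$, are then carried onto one another by homeomorphism germs of $(\K^n,0)$.

\subsection{An algebraic model in more variables}
\label{subsec:model}

Let $C$ be as in Lemma~\ref{lem:descent}. Theorem~\ref{thm:BPR}, applied to a presentation of $C$, factors the inclusion $C\subset\K\{x\}$ into a homomorphism $C\to\K\langle x,z\rangle$ and a substitution $z=\bar z(x)$. Since $\K\langle x,z\rangle$ is the henselization of $\K[x,z]$ at the origin, the first map factors through an \'etale $\K[x,z]$-algebra $S$. The partial derivatives in $x$ and $z$ act on $S$. Let $F\in S$ be the image of $f$, regarded also as a series, so that $f=F(x,\bar z(x))$.

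Let $\hat z\in\C\{x\}^l$ be congruent to $\bar z$ modulo $(x)^2$, and set $\hat f=F(x,\hat z(x))$. By Lemma~\ref{lem:descent}, the function $F(x,\hat z(x)+w)$ has a simultaneous resolution. But this is just $F$ in other coordinates. Lemma~\ref{lem:restrict} and Theorem~\ref{thm:nonchar}, applied both to $\hat z$ and to $\bar z$, therefore give:
\begin{itemize}
\item[(a)] The substitution $z=\hat z(x)$ maps $V^\gamma B_F$ into $V^\gamma B_{\hat f}$.
\item[(b)] $N$ has the same order on the stalks at the origin of $M^\gamma_{\hat f}$, $M_F^\gamma$ and $M_f^\gamma$. In particular, if one of these stalks is zero, then so are the others.
\end{itemize}

\subsection{Incorporating the functional equation}
\label{subsec:functional}

Choose an integer $\ell$ greater than all roots of $b_f(-s)$, and put $c(s)=b_f(s)b_f(s+1)\cdots b_f(s+\ell-1)$. Then $c(s)f^s\in\DD[s]f^{s+\ell}$. By the chain rule, there are finitely many $h_{\nu,k}\in\K\{x\}$ such that
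\begin{equation}
\label{eq:functional}
c(s)F^s\big|_{z=\bar z(x)}=\sum_{\nu,k}h_{\nu,k}(x)\,s^k\,\bigl(\p^\nu F^{s+\ell}\bigr)\big|_{z=\bar z(x)},
\end{equation}
where the $\p^\nu$ are partial derivatives in $(x,z)$. (If $\K=\R$, take real parts of the coefficients.) The derivatives of $\bar z$ have been absorbed in the $h_{\nu,k}$, which we treat as independent unknowns. Let $\bar S\subset\K\{x\}$ be the image of $S$. After cancelling a power of $F$ and comparing coefficients of $s$, \eqref{eq:functional} becomes a finite system of polynomial relations among the $h_{\nu,k}$ and elements of $\bar S$.

Let $C'\subset\K\{x\}$ be the $\K[x]$-algebra generated by $\bar S$, the $h_{\nu,k}$, the units $u_i$, and the coefficients of the $f_i$. It is finitely generated and contains $C$.

\begin{lemma}
\label{lem:upper}
Let $\vp:C'\to\K\{x\}$ be a homomorphism of $\K[x]$-algebras, congruent to the inclusion modulo $(x)^2$, and let $\hat f=\vp(f)$ be non-zero. Then \textup{(b)} holds for $\hat f$, and no root of $b_{\hat f}$ is greater than the largest root of $b_f$ in its class modulo $\Z$.
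\end{lemma}

\begin{proof}
Put $\hat z=\vp(\bar z)$. The composite $S\to C'\to\K\{x\}$ and the substitution $z=\hat z(x)$ agree on $\K[x,z]$, and they agree modulo $(x)$. As $S$ is \'etale, they are equal. Thus $\hat f=F(x,\hat z(x))$, properties (a) and (b) hold, and \eqref{eq:functional} remains valid with $\hat z$ and $\vp(h_{\nu,k})$ in place of $\bar z$ and $h_{\nu,k}$.

We have $\p^\nu F^{s+\ell}\in\tau^\ell G_F\subset V^\ell B_F$. So, by (a), $c(s)\hat f^s\in V^\ell B_{\hat f}$. Hence, for $\gamma<\ell$, the component $\delta_\gamma$ of $\hat f^s$ is zero unless $c(-\gamma)=0$. By (b), we need only consider classes which contain a root of $b_f$. If $-\gamma$ is greater than the largest such root in its class, then $\gamma<\ell$ and $c(-\gamma)\neq0$. So $\delta_\gamma=0$, and $-\gamma$ is not a root of $b_{\hat f}$, by Lemma~\ref{lem:roots}.
\end{proof}

\subsection{A family with Nash members accumulating at $f$}
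\label{subsec:family}

Apply Theorem~\ref{thm:BPR} to a presentation of $C'$, with the nesting prescribed by the normal system. This factors the inclusion $C'\subset\K\{x\}$ into a homomorphism $C'\to\K\langle x,\eta\rangle$ and a substitution $\eta=\bar\eta(x)$. Write $\bar\eta=\sum_{k\geq1}\bar\eta^{(k)}$, with $\bar\eta^{(k)}$ homogeneous of degree $k$. For a single variable $w$, set
\[
\eta(x,w)=\sum_{k\geq1}\chi_k(w)\,\bar\eta^{(k)}(x),\qquad\chi_k(w)=\prod_{i\geq1,\ \mu+2^i\leq k}(1-iw),
\]
where $i$ runs through the positive integers. For $|w|\leq1$ we have $|\chi_k(w)|\leq(1+\log_2k)^{\log_2k}$. This bound grows subexponentially, so the series converges for small $x$ and $|w|<1$. Moreover, $\eta(x,0)=\bar\eta(x)$, the series $\eta(x,w)$ is congruent to $\bar\eta(x)$ modulo $(x)^{\mu+1}$, and $\eta(x,1/i)$ is a polynomial for every integer $i\geq2$. Each component of $\eta(x,w)$ involves only those variables $x$ which occur in the corresponding component of $\bar\eta$.

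Substituting $\eta=\eta(x,w)$, we obtain a homomorphism $\vp:C'\to\K\{x,w\}$. It is congruent to the inclusion modulo $(x)^{\mu+1}$, and equal to it at $w=0$. For large $i$, its specialization $\vp_i$ at $w=1/i$ takes values in $\K\langle x\rangle$.

\subsection{Proof of Theorem~\ref{thm:approx}}

Let $H=\vp(f)$, and let $\hat f=\vp_i(f)=H_{1/i}$, with $i$ large. Then $\hat f$ is Nash and satisfies (i). The image under $\vp$ of the normal system of $f$ is a normal system with parameter $w$, so (ii) follows from Varchenko's theorem.

By Lemma~\ref{lem:upper} and Remark~\ref{rem:chain}(1), the roots of $b_{\hat f}$ and $b_f$ meet the same classes, and the upper bound in (iii) holds. For the lower bound, let $-\gamma$ be the smallest root of $b_f$ in one of these finitely many classes. By Remark~\ref{rem:chain}(2), the finitely many non-zero sections $N^k\delta_\gamma$ generate $M_f^\gamma$ at the origin. By Lemma~\ref{lem:descent}, $H$ has a simultaneous resolution. So, by Lemma~\ref{lem:restrict}, the module $M_H^\gamma$ is non-characteristic, and it restricts to $M_f^\gamma$ at $w=0$ and to $M^\gamma_{\hat f}$ at $w=1/i$. Lemma~\ref{lem:Nakayama} now shows that $G^\gamma=M^\gamma$ at the origin for $\hat f$ as well, if $i$ is large. Hence $b_{\hat f}$ has no root smaller than $-\gamma$ in this class, which proves (iii).

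Finally, if $-\gamma$ is the only root of $b_f$ in its class, then by (iii) the same is true for $b_{\hat f}$. The two multiplicities agree, by Remark~\ref{rem:chain}(3) and property (b). This proves (iv).
\qed

\end{document}
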